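\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fe}{\mathfrak e}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title{Landau damping on the circle: slow decay of smooth perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
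For the Vlasov--Poisson system on $\T\times\R$ we construct arbitrarily small $C^\infty$ perturbations of the Maxwellian, or of any Schwartz equilibrium, whose field decays slowly however many derivatives are small. With velocity tails $|v|^{-q}$ the field is at least $t^{-1+1/q-o(1)}$ along a sequence of times. It can fail to be $O(1/t)$ for Schwartz data, and it can fail to decay at any algebraic rate for data of finite mass. These solutions do not scatter in any Sobolev space of positive order. In the opposite direction, every solution that traps no particles and has uniformly controlled tails is damped, whatever its size, and its density satisfies $\int_t^\infty\norm{\rho-\bar\rho}_{L^2}^2\lesssim 1/t$. Our examples show that this exponent is optimal. The construction rests on fully nonlinear pulses, described by M\"obius maps of the disc, which have no echo.
\end{abstract}

\setcounter{tocdepth}{1}
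{\small\tableofcontents}

\section{Introduction}

A collisionless plasma, or a self-gravitating gas, on the circle $\T=\R/2\pi\Z$ is described by a distribution $f(t,x,v)\ge0$ that solves
\begin{equation}\label{VP}
\left\{
\begin{array}{l}
\partial_tf+v\,\partial_xf+E\,\partial_vf=0,\qquad E=-\partial_x\phi,\\[1mm]
-\partial_x^2\phi=\varsigma\,(\rho-\bar\rho),\qquad \rho(t,x)=\int_\R f(t,x,v)\,dv,\\[1mm]
f(0,x,v)=f_{in}(x,v).
\end{array}\right.
\end{equation}
Here $\bar\rho$ is the mean of $\rho$, and $\varsigma=1$ for electrostatic and $\varsigma=-1$ for gravitational forces. Every function $\mu(v)$ is an equilibrium. If $\mu$ satisfies the stability condition of Penrose \cite{Penrose}, as the Maxwellian does for $\varsigma=1$, the linearized field decays. This is Landau damping \cite{Landau}. The rate is set by the smoothness of the perturbation. If all derivatives of the perturbation are integrable, the linearized field decays faster than any power of $t$.

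Damped solutions of the nonlinear system were first built by Caglioti and Maffei \cite{CM}. Mouhot and Villani \cite{MV} proved that all small analytic perturbations are damped and that they \emph{scatter}: $f(t,x+tv,v)$ converges in a strong norm. Bedrossian, Masmoudi and Mouhot \cite{BMM} reached the Gevrey classes of order less than $3$. A shorter proof is in \cite{GNR}, and the order $3$ is treated in \cite{IPWW}. So much regularity is needed because of plasma echoes \cite{GOM}. A wave that has phase mixed can be refocused by a later field, and chains of such events amplify high frequencies \cite{MV}.

The behavior below the Gevrey threshold is raised as an open question in \cite{BMM}. Lin and Zeng \cite{LZ} found undamped traveling waves near any equilibrium in $H^\sigma$ for $\sigma<3/2$, and showed that there are none near a stable equilibrium for $\sigma>3/2$. For smoother data, Bedrossian \cite{Bed} produced finite echo chains that inflate high Sobolev norms, and pointed out that this leaves open whether solutions scatter in lower norms. Zillinger \cite{Zil} analyzed echo chains for the equation linearized at a mixed wave, and Zhao and Zi \cite{ZZ} proved norm inflation in the presence of weak collisions. Recently Luo \cite{Luo} built a global solution with infinitely many chains. Its profile diverges in $H^{1000}$ and still scatters in $H^{18}$. In the collisionless constructions of \cite{Bed,Luo} the echoes remain a small correction to free transport, and the fields they exhibit are of the size of a high power of $1/t$. On the physical side, Isichenko \cite{Isi} argued heuristically that nonlinear damping in one dimension should be as slow as $1/t$.

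We show here that smoothness of any finite order buys neither fast decay nor scattering in a Sobolev space of positive order. For small $C^\infty$ data the field of a single solution can decay more slowly than $1/t$, and even more slowly than every power of $t$. We also prove that some damping survives with no assumption of smallness, stability or high regularity, as long as particles are not trapped. The two results meet at the same exponent.

\subsection{The main results}

For $q\ge1$ and $n\ge0$ set
\begin{equation}\label{norms}
\omega_q(v)=\frac{\jap v^{-q}}{\log^2(e+v^2)},\qquad
\norm{u}_{n,q}=\max_{|\alpha|\le n}\ \sup_{x,v}\frac{|\partial^\alpha_{x,v}u(x,v)|}{\omega_q(v)} .
\end{equation}
The logarithm makes $\omega_1$ integrable. Data for which all the norms $\norm\cdot_{n,1}$ are finite launch a unique global solution (Lemma \ref{lem:cauchy}), and we only consider such solutions. An \emph{orbit} is a solution of $\ddot\gamma=-\phi_x(t,\gamma)$.

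\begin{definition}\label{def:trap}
A solution of \eqref{VP} is \emph{non-trapping} if no orbit has conjugate points. That is, along every orbit $\gamma$ the solution of
\begin{equation}\label{jacobi}
\ddot\xi=-\phi_{xx}(t,\gamma(t))\,\xi
\end{equation}
with $\xi(0)=0$ and $\dot\xi(0)=1$ is positive for all $t>0$.
\end{definition}

Conjugate points appear when particles bounce in a potential well, as they do in any nontrivial traveling wave. The small Gevrey solutions of \cite{MV,BMM} are non-trapping, because $\int t\norm{\phi_{xx}}_\infty dt$ is small for them.

\begin{theorem}[Slow damping]\label{thm:slow}
Let $\mu(v)\ge0$ be a Schwartz function and let $\varsigma=\pm1$, $N\ge1$ and $\epsilon>0$.
\begin{itemize}
\item[(a)] For every $q\ge1$ there is $f_{in}\ge0$, with $\norm{f_{in}-\mu}_{N,q}\le\epsilon$ and $\norm{f_{in}}_{n,q}<\infty$ for all $n$, whose solution satisfies, for every $p>1-1/q$,
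\begin{equation}\label{slow}
\limsup_{t\to\infty}\,t^{p}\norm{E(t)}_{L^2}=\infty,\qquad
\limsup_{t\to\infty}\,t^{1+p}\int_t^\infty\norm{\rho(t')-\bar\rho}_{L^2}^2\,dt'=\infty .
\end{equation}
\item[(b)] There is a Schwartz function $f_{in}\ge0$, with $\norm{f_{in}-\mu}_{N,N}\le\epsilon$, whose solution satisfies
\[
\limsup_{t\to\infty}\,t\,\norm{E(t)}_{L^2}=\infty .
\]
\end{itemize}
In both cases the solution is non-trapping, $\sup_t\norm{f(t)}_{0,1}<\infty$, and
\begin{equation}\label{noscatter}
\limsup_{t\to\infty}\Big\lVert\int_\T f(t,x,\cdot)\,dx\Big\rVert_{H^\sigma(\R)}=\infty\qquad\text{for every }\sigma>0 .
\end{equation}
In particular $f(t,x+tv,v)$ is unbounded in $H^\sigma$ for every $\sigma>0$.
\end{theorem}

\begin{theorem}[Damping without trapping]\label{thm:damp}
Let $f\ge0$ be a non-trapping solution of \eqref{VP} with $A=\sup_t\norm{f(t)}_{0,1}<\infty$. Then $\norm{E(t)}_{L^\infty}\to0$ as $t\to\infty$, and
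\begin{equation}\label{damp}
\int_t^\infty\norm{\rho(t')-\bar\rho}_{L^2}^2\,dt'\le\frac{C(A)}{t}\qquad\text{for all }t>0 .
\end{equation}
\end{theorem}

\begin{remark}
For $q=1$ the perturbation in Theorem \ref{thm:slow} is small in $W^{N,1}\cap W^{N,\infty}$ and the field has no algebraic rate of decay. By \eqref{slow}, the power $1/t$ in \eqref{damp} cannot be improved, even for smooth data close to a Maxwellian.
\end{remark}

\begin{remark}
In one dimension the theorem of \cite{BMM} asks that the perturbation and its product with $v$ be small in an $L^2$ Gevrey norm. The choice $q=3/2$ gives the same velocity localization with Sobolev in place of Gevrey smallness. The stretched exponential decay of \cite{BMM} is then replaced by the lower bound $t^{-1/3-o(1)}$ along a sequence. For $q=3$ the energy is finite and the lower bound is $t^{-2/3-o(1)}$.
\end{remark}

\begin{remark}
No stability condition on $\mu$ is used, although the interesting case is the stable one. If $\mu\not\equiv0$, the symmetry $f\mapsto\lambda f(\lambda t,x,v/\lambda)$ with $\lambda$ close to $1$ lets one give $f_{in}$ the same mass as $\mu$. Multiplying by a fixed probability density in the other velocity variables gives slowly damped solutions near the Maxwellian on $\T^d\times\R^d$ for every $d$.
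\end{remark}

\begin{remark}
We do not decide whether small smooth data on the circle can produce a field that does not tend to zero. By Theorem \ref{thm:damp}, such a solution would have to trap particles or lose control of its tails. Our lower bounds hold during short pulses and not at all large times, and our data are $C^\infty$ but are not claimed to be Gevrey.
\end{remark}

\subsubsection{Notation and conventions}
We write $\jap v=(1+v^2)^{1/2}$. Fourier coefficients on $\T$ are $u_k=\frac1{2\pi}\int ue^{-ikx}dx$, and $\hat u(s)=\int u(v)e^{-ivs}dv$. The \emph{profile} of $f$ is $g(t,z,v)=f(t,z+tv,v)$, so that $\rho_k(t)=\hat g_k(t,kt)$. Potentials have mean zero in $x$. We fix an even function $\beta\in C_c^\infty(-2,2)$ with $0\le\beta\le1$ and $\beta=1$ on $[-1,1]$. A \emph{symbol} is a smooth function whose bounds improve by a factor $\jap v^{-1}$ with each $v$ derivative, as those of $\omega_q$ do.

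\section{Outline of the proof}

\subsection{The mechanism, and comparison with earlier constructions}

Start from a freely streaming wave $\epsilon\,\omega_q(v)\cos(x-tv)$. At a late time $T$ it oscillates on the scale $1/T$ in velocity. A pulse of field that changes velocities by about $1/T$ therefore deforms it at order one. In general the deformed wave refocuses later into an echo of size $\epsilon$, far larger than the pulse, and control of the solution is lost.

There is one family of exceptions. Suppose that the pulse changes the velocity at the point $x$ by $(\Theta(x)-x)/T$, where $e^{i\Theta}$ is a M\"obius map of the unit disc evaluated at $e^{ix}$. The harmonic $e^{im(x-Tv)}$ becomes $e^{im\Theta(x)}e^{-imTv}$. For $m>0$ the function $e^{im\Theta}$ has no negative Fourier modes, so nothing refocuses. The pulse is fully nonlinear and has no echo.

To act in this way on all velocities $|v|\lesssim\ell$, the pulse must last a time $1/\ell$, so its amplitude is $\ell/T$. It must be emitted by the plasma itself, by a wave of amplitude $1/T$ on $|v|\lesssim\ell$ that focuses at time $T$. That wave can be obtained as the echo of earlier pulses, weaker by a factor of about $1/(T\omega_q(\ell))$. These are in turn echoes of still weaker pulses. The chain is the one identified in \cite{MV} and used in \cite{Bed,Luo}, read backwards from its last pulse. If $\ell=T^a$ with $a<1/q$, each step gains a power of $T$, and finitely many steps reduce the error in the Poisson equation to an arbitrarily high power of $1/T$. This is done in \S\ref{sec:echo}.

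The remaining error cannot be removed by a stability estimate, since the same echoes would amplify it. We keep the field fixed instead and change the data. For a given field, the density depends linearly on the data through an X-ray type transform. In \S\ref{sec:linear} we invert this transform with polynomial bounds. The argument follows the surjectivity theorem of Pestov and Uhlmann for simple surfaces \cite{PU} and uses the energy identity of Mukhometov \cite{Muk} and Pestov. Choosing the field first and the particles afterwards is also familiar from the control theory of \eqref{VP} \cite{Glass}.

Finally we repeat the construction at widely separated times, as in \cite{Luo}, and recover the initial data by solving backwards, as in \cite{CM,Bed}. Theorem \ref{thm:damp} is independent of all this. It is a weighted form of Hopf's argument for tori without conjugate points \cite{Hopf}, which was carried over to Newton's equations in \cite{BP}.

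\subsection{Admissible profiles}

Between pulses the solution will be in free flight, with a profile of the following type. For $g(z,v)$ on $\T\times\R$ put $g_+(\zeta,v)=\sum_{m\ge1}g_m(v)\zeta^m$ for $|\zeta|\le1$.

\begin{definition}
A real smooth function $g(z,v)$ is \emph{$(q,t_0)$-admissible} if
\begin{itemize}
\item[(A1)] $g-\omega_q(v)(c_0+c_1\cos z)$ is a Schwartz function for some constants $c_0,c_1$;
\item[(A2)] $\hat g_k(s)=0$ whenever $k\neq0$ and $s/k\ge t_0$;
\item[(A3)] for some $c>0$ we have $g\ge c\,\omega_q$, and $|\partial_\zeta g_+|\ge c\,\omega_q$ for $|\zeta|\le1$.
\end{itemize}
\end{definition}

By (A2), $g(x-tv,v)$ solves \eqref{VP} with $E=0$ for $t\ge t_0$. The second half of (A3) will guarantee that $g$ can produce any echo we ask for.

\subsection{The inductive step}

\begin{proposition}[One pulse]\label{prop:step}
Let $g$ be $(q,t_0)$-admissible with $t_0\ge2$, and let $0<a<1/q$ and $N\ge1$. For all large $T$ there is a solution of \eqref{VP} on $[t_0,\infty)$, with all norms $\norm{f(t)}_{n,q}$ finite, whose potential $\phi$ and profile $g(t)$ have the following properties.
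\begin{itemize}
\item[(i)] $\norm{g(t_0)-g}_{N,q}\to0$ as $T\to\infty$.
\item[(ii)] $\phi=0$ for $t\ge T^2$, $\ \int t\norm{\phi_{xx}}_\infty dt\le\frac14$, and $\int\norm{\phi_{xx}}_\infty dt=O(1/T)$.
\item[(iii)] $|\phi_1(t)|\ge c_*T^{a-1}$ for $|t-T|\le\frac12T^{-a}$, where $c_*>0$ is an absolute constant.
\item[(iv)] The final profile $g^\sharp=g(T^2)$ satisfies (A2) with $T^2$ in place of $t_0$, and (A3). Moreover $\norm{g^\sharp-g}_{n,q+1}<\infty$ for all $n$.
\item[(v)] The mean $g^\sharp_0$ satisfies $\norm{g_0^\sharp}_{H^\sigma(\R)}\to\infty$ as $T\to\infty$, for every $\sigma>0$.
\end{itemize}
\end{proposition}

Sections \ref{sec:tools}--\ref{sec:echo} prove this proposition. Theorem \ref{thm:damp} is proved in \S\ref{sec:damp} and Theorem \ref{thm:slow} in \S\ref{sec:final}.

\section{Toolbox}\label{sec:tools}

\subsection{The Cauchy problem}

\begin{lemma}\label{lem:cauchy}
Let $q\ge1$. Data with $\norm{f(t_*)}_{n,q}<\infty$ for all $n$ launch a unique solution of \eqref{VP} for all $t\in\R$, and these norms are locally bounded in time. Given $n\ge1$ and a compact interval $I$, any other such solution $\tilde f$ satisfies $\sup_I\norm{\tilde f-f}_{n,q}\le C\norm{\tilde f(t_*)-f(t_*)}_{n,q}$, provided the last norm is at most $1$.
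\end{lemma}

\begin{proof}
This is the classical one-dimensional theory, and we recall the estimates. The field is bounded by the conserved $L^1$ norm of $f$. On $I$ velocities therefore change by a bounded amount, $\omega_q$ changes by a bounded factor along orbits, and $\phi_{xx}$ is bounded. Since $\norm{E}_{C^{n+1}}\le C\norm f_{n,q}$, induction on $n$ bounds all derivatives of the flow and of $f$. The difference $\tilde f-f$ is transported by the field $\tilde E$ with source $(E-\tilde E)\partial_vf$, and Gr\"onwall's inequality gives the last claim. The same estimates make the usual iteration converge.
\end{proof}

\subsection{Orbits in a weakly focusing field}

In the rest of this section and in \S\ref{sec:linear}, $\phi$ is a given smooth real potential such that, for some $\tau>2$ and constants $B_n$,
\begin{equation}\label{W}
\operatorname{supp}\phi\subset[2,\tau]\times\T,\qquad \int t\norm{\phi_{xx}(t)}_\infty dt\le\tfrac14,\qquad \norm\phi_{C^n_{t,x}}\le B_n\tau^n\quad(n\ge0).
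\end{equation}
We study the linear equation
\begin{equation}\label{lin}
XF=0,\qquad X=\partial_t+v\,\partial_x-\phi_x\,\partial_v .
\end{equation}
We write $P\preceq P'$ if $P\le C\tau^{C'}P'$, where the exponent $C'$ depends only on the orders of the derivatives and weights involved, while $C$ may also depend on the $B_n$.

Let $t'\ge0$ and let $\xi$ solve \eqref{jacobi} with $\xi(t')=0$, $\dot\xi(t')=1$. Then $\xi(t)=t-t'-\int_{t'}^t(t-\sigma)\phi_{xx}\xi\,d\sigma$. By \eqref{W} this gives first $|\xi(t)|\le\frac43(t-t')$ and then
\begin{equation}\label{jacobibound}
\tfrac23\le\frac{\xi(t)}{t-t'}\le\tfrac43,\qquad \tfrac23\le\dot\xi(t)\le\tfrac43\qquad(t>t').
\end{equation}
The next lemma says that fast particles average out the field.

\begin{lemma}\label{lem:NR}
Let $I$ be an interval of length $\preceq1$, let $u\in\R$, and let $\gamma\in C^3(I)$ satisfy $|\gamma'-u|+|\gamma''|\preceq1$ and $|\gamma'''|\preceq\jap u$. Let $\Phi(s,x)$ have mean zero in $x$, with $\norm\Phi_{C^2}\preceq1$. Then
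\[
\Big|\int_Ic(s)\,\Phi(s,\gamma(s))\,ds\Big|\preceq\jap u^{-1}\norm c_{C^1}.
\]
If at each end of $I$ either $c$ or $\Phi(s,\cdot)$ vanishes, the integral is $\preceq\jap u^{-2}\norm c_{C^2}$.
\end{lemma}

\begin{proof}
We may assume that $|u|\ge1$ and $|\gamma'|\ge|u|/2$. With $\Phi_1=\partial_x^{-1}\Phi$ we have
\[
\Phi(s,\gamma)=\frac1{\gamma'}\Big(\frac d{ds}\big[\Phi_1(s,\gamma)\big]-(\partial_s\Phi_1)(s,\gamma)\Big).
\]
One integration by parts gives the first bound, and uses only $\norm{\Phi}_{C^1}$. In the second case there are no boundary terms. The new amplitudes $c/\gamma'$ and $(c/\gamma')'$ have $C^1$ norms $\preceq|u|^{-1}\norm c_{C^2}$, and we apply the first bound again.
\end{proof}

\begin{lemma}\label{lem:flow}
\begin{itemize}
\item[(a)] In the variables $(z,v)=(x-tv,v)$, the flow of $X$ between any two nonnegative times differs from the identity by a map that is $\preceq\jap v^{-1}$, together with each of its derivatives.
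\item[(b)] Given $t\ge0$ and $x,v\in\R$, exactly one orbit has $\gamma(t)=x$ and final velocity $v$. For $\sigma\ge\tau$ it equals $Y+\sigma v$, where
\[
Y(t,x,v)=x-tv+D(t,x,v),\qquad |D_x|\le\tfrac13,\qquad|\partial^\alpha_{t,x,v}D|\preceq\jap v^{-1}.
\]
The function $D$ is periodic in $x$ and vanishes for $t\ge\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Only times in $[0,\tau]$ matter. The derivatives of an orbit with respect to its data solve \eqref{jacobi}, with sources that involve derivatives of lower order. By \eqref{jacobibound} and induction they are $\preceq1$, and so are their time derivatives. The increments of $z$ and $v$ are $\int\sigma\phi_x(\sigma,\gamma)d\sigma$ and $-\int\phi_x(\sigma,\gamma)d\sigma$. Differentiate these and apply Lemma \ref{lem:NR}.

(b) Write $\gamma(t+\theta)=x+\theta v+d(\theta)$. The conditions on $\gamma$ are equivalent to
\[
d(\theta)=\int_0^\infty\min(\theta,\theta')\,\phi_x\big(t+\theta',x+\theta'v+d(\theta')\big)\,d\theta' .
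\]
The right side is a contraction in $L^\infty$ with constant $\frac14$. Hence $|\partial_xd|\le\frac13$, and by induction all derivatives of $d$ and $d'$ in $(t,x,v)$ are $\preceq1$. Now $D=d(\infty)$, and Lemma \ref{lem:NR} gives the decay in $v$.
\end{proof}

\begin{lemma}\label{lem:two}
Given distinct $t,t'\ge0$ and $x,x'\in\R$, exactly one orbit has $\gamma(t)=x$ and $\gamma(t')=x'$. Put $V=\dot\gamma(t')$ and $J=|\partial_xV|$. Then $J$ is symmetric in the two points, and
\[
J=\frac1{|t-t'|}+|t-t'|\,b(t,x,t',x').
\]
Here $b$ is smooth, also across $t=t'$, and vanishes if $t,t'\ge\tau$. For $\Delta=t-t'\ge0$,
\begin{equation}\label{bbound}
|\partial_x^n\,\partial^\alpha_{t,t',x'}b|\preceq\jap\Delta^{-2-n}\Big\langle\frac{x-x'}{\jap\Delta}\Big\rangle^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Parametrize time by $t'+\theta\Delta$ with $\theta\in[0,1]$, and write $\gamma=x'+\theta(x-x')+d(\theta)$. Let $\mathsf G(\theta,\theta')=\min(\theta,\theta')(1-\max(\theta,\theta'))$. The boundary value problem becomes
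\begin{equation}\label{dfix}
d(\theta)=\Delta^2\int_0^1\mathsf G(\theta,\theta')\,\phi_x\big(t'+\theta'\Delta,\gamma(\theta')\big)\,d\theta' .
\end{equation}
For either sign of $\Delta$ this is a contraction with constant $\frac14$. So $d$ exists, is unique and is smooth in all the parameters. We have
\begin{equation}\label{Vb}
V=\frac{x-x'}\Delta+\Delta\int_0^1(1-\theta)\,\phi_x\,d\theta,\qquad
\partial_xV=\frac1\Delta+\Delta b,\qquad b=\int_0^1(1-\theta)\,\phi_{xx}\,\partial_x\gamma\,d\theta .
\end{equation}
Also $\partial_xV=1/\xi(t)$, where $\xi$ solves \eqref{jacobi} with $\xi(t')=0$, $\dot\xi(t')=1$. Since Wronskians are constant, exchanging $t$ and $t'$ only changes the sign of $\xi(t)$. So $J$ is symmetric, and by \eqref{jacobibound} $\partial_xV$ has the sign of $\Delta$.

Let $\Delta\ge0$ and take all derivatives at fixed $\theta$. No factor $x-x'$ is then ever produced. On the support of $\phi$ we have $\theta\preceq\jap\Delta^{-1}$. Let $\partial$ denote any derivative $\partial_x^n\partial^\alpha_{t,t',x'}$. Induction on the order in \eqref{dfix} gives
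\[
|\partial_\theta^i\partial d|\preceq\jap\Delta^{i-n}\qquad(i=0,1,2).
\]
On the support of $\phi$ the same bounds hold for $\partial\gamma$ if $\partial$ has positive order. Hence $\partial b$ is a sum of integrals $\int_0^1c\,\Phi\,d\theta$, where $\Phi$ is a derivative of $\phi$ evaluated along the orbit and $|\partial_\theta^ic|\preceq\jap\Delta^{i-1-n}$. Each $c$ contains the factor $1-\theta$ and a derivative of $\partial_x\gamma$, so it vanishes at $\theta=1$ and at $\theta=0$. Apply the second part of Lemma \ref{lem:NR} in the variable $s=\theta\jap\Delta$, with $u=(x-x')/\jap\Delta$.
\end{proof}

The same formulas show that the density varies no faster in time than the field does, even if the data have no velocity moments.

\begin{lemma}\label{lem:time}
Assume in addition that $\int t\norm{\partial_t^i\partial_x^n\phi}_\infty dt\le C_{i,n}L^i$ for all $i,n$, where $L\ge1$. Let $F$ solve \eqref{lin}, with $F(0)=g$ satisfying (A1). Then its density satisfies
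\[
|\partial_t^i\partial_x^n\rho(t,x)|\le C'_{i,n}\,t\,L^i\qquad(t\ge1),
\]
where the constants depend only on $g$ and the $C_{i,n}$.
\end{lemma}

\begin{proof}
Take $t'=0$ in Lemma \ref{lem:two}, so that $\rho(t,x)=\int_\R g(x',V)\,J\,dx'$. Since $t^2\mathsf G\,d\theta'\le\sigma\,d\sigma$ with $\sigma=\theta't$, induction in \eqref{dfix} gives $|\partial_t^i\partial_x^nd|\le CL^i$. By \eqref{Vb}, the same bound holds for the derivatives of $V-(x-x')/t$ and of $J$. Thus $|\partial_t^i\partial_x^nV|\le C\jap VL^i$. As $g$ is a symbol, the differentiated integrand is at most $CL^i\omega_q((x-x')/t)$.
\end{proof}

\section{Prescribing the density in a given field}\label{sec:linear}

Let $\cS$ be the space of smooth real functions on $\R\times\T$ that have mean zero in $x$ and for which all the norms
\[
[\psi]_n=\sum_{|\alpha|\le n}\norm{\jap t^n\partial^\alpha_{t,x}\psi}_{L^2(\R\times\T)}
\]
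are finite.

\begin{proposition}\label{prop:control}
Assume \eqref{W}. For every $r\in\cS$ there is a real solution $F$ of \eqref{lin}, with Schwartz profile, such that $\int F\,dv=r$ for $t\ge2$. For all $n$ and $q$ there is $n'=n'(n,q)$ such that
\[
\sup_{t\ge0}\norm{F(t,z+tv,v)}_{n,q}\preceq[r]_{n'} .
\]
\end{proposition}

\begin{proof}
\emph{Step 1. The adjoint.} Let $\gamma_{y,v}$ be the orbit that equals $y+tv$ for $t\ge\tau$. For $\psi\in\cS$ supported in $t\ge1$ define
\[
I\psi(y,v)=\int\psi(t,\gamma_{y,v}(t))\,dt,\qquad P\psi=I\psi-(I\psi)_0 .
\]
By Lemma \ref{lem:flow}(b), the Fourier coefficients in $y$ are
\[
(I\psi)_j(v)=\frac1{2\pi}\iint\psi\,e^{-ijY}Y_x\,dx\,dt,\qquad (I\psi)_0(v)=\frac1{2\pi}\iint\psi\,D_x\,dx\,dt .
\]
The mean $(I\psi)_0$ and its derivatives are $\preceq\jap v^{-1}[\psi]_0$. For $j\ne0$ we can integrate by parts in $x$, since $Y_x\ge\frac23$. When $|v|>2\sup|D_t|$ we can also integrate by parts in $t$, since $Y_t=-v+D_t$. Each $v$ derivative costs a factor $\preceq|j|\jap t$. So $P\psi$ is a Schwartz function, and each of its seminorms is $\preceq[\psi]_n$ for some $n$.

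Let $F_\psi$ be the solution of \eqref{lin} with final profile $P\psi$, and let $\rho_\psi$ be its density. It has mean zero. Since the flow preserves area,
\begin{equation}\label{dual}
\jap{\rho_\psi,\psi'}=\jap{P\psi,I\psi'}=\jap{P\psi,P\psi'} .
\end{equation}

\emph{Step 2. The normal operator.} We claim that
\begin{equation}\label{normal}
\rho_\psi=2\pi|\partial_x|^{-1}\psi+K\psi,
\end{equation}
where $K$ is the projection to functions of mean zero of the operator with kernel
\[
|t-t'|\sum_{l\in\Z}b(t,x+2\pi l,t',x')-\frac1{2\pi}\int D_x(t,x,v)D_x(t',x',v)\,dv .
\]
The second term accounts for the means $(I\psi)_0$ in \eqref{dual}. To compute $\jap{I\psi,I\psi'}$, insert the cutoff $\beta(v/R)$ and let $R\to\infty$. For fixed $t,t'$ label the orbits by $(x',x)\in\T\times\R$, so that $dy\,dv=J\,dx'dx$.

By Lemma \ref{lem:flow}(a), the mean velocity $u=(x-x')/(t-t')$ differs from $v$ by $O(\jap v^{-1})$. Replacing $\beta(v/R)$ by $\beta(u/R)$ therefore changes the integral by $O(1/R)$. The part $|t-t'|b$ of $J$ gives the first term of the kernel, by \eqref{bbound} and dominated convergence. The part $1/|t-t'|$ gives the integral that one would have for $\phi=0$. In that case $(I\psi)_k(u)=\int\psi_k(t)e^{ikut}dt$, and Plancherel's theorem gives $2\pi\jap{|\partial_x|^{-1}\psi,\psi'}$. This proves \eqref{normal}.

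The kernel vanishes when $t,t'\ge\tau$. By \eqref{bbound} with $n$ large, its part of mean zero decays rapidly in $|t-t'|$. Hence $K$ has a kernel $|t-t'|K_1+K_2$, where $K_1,K_2$ are smooth and all their derivatives are $\preceq\jap t^{-n}\jap{t'}^{-n}$ for every $n$.

Fix a smooth function $\kappa(t)\in[0,1]$ that vanishes for $t\le1$ and equals $1$ for $t\ge2$. Put
\[
\cK=\frac1{2\pi}|\partial_x|^{1/2}\kappa K\kappa|\partial_x|^{1/2}.
\]
Since $\partial_t^2|t-t'|=2\delta_{t=t'}$, we have
\begin{equation}\label{gain}
[\cK\varphi]_{n+1}\preceq[\varphi]_n\qquad(n\ge0).
\end{equation}
Thus $\cK$ is compact and self-adjoint on the functions of mean zero in $L^2(\R\times\T)$. For $\varphi\in\cS$ and $\psi=\kappa|\partial_x|^{1/2}\varphi$, \eqref{dual} and \eqref{normal} give
\begin{equation}\label{positive}
\jap{(1+\cK)\varphi,\varphi}=\frac1{2\pi}\norm{P\psi}_2^2+\norm{(1-\kappa^2)^{1/2}\varphi}_2^2 .
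\end{equation}

\emph{Step 3. Quantitative injectivity.} We show that for some absolute $n$,
\begin{equation}\label{pestov}
\norm{\psi_x}_2^2\preceq\norm{P\psi}_2^{1/4}[\psi]_n^{7/4}.
\end{equation}
By density we may assume that $\psi$ has compact support in time. Let $u$ solve $Xu=\psi$ with $u=0$ for $t\le1$. For large $t$ we have $u=U(x-tv,v)$ with $U=I\psi$. By Lemma \ref{lem:NR}, the functions $u$, $u_x$ and $u_v$ are $O(\jap v^{-1})$, locally uniformly in time.

Along each orbit let $m=\dot\xi/\xi$, with $\xi$ as in \eqref{jacobibound} for $t'=0$. Then
\[
Xm=-m^2-\phi_{xx},\qquad 0<m\le2/t .
\]
For $t\ge\tau$ we have $m=1/(t-t_*)$, where $t_*$ depends on the orbit and $|t_*|\le\tau$. Put $Z=u_x+mu_v$. From $Xu_v=-u_x$ and $Xu_x=\psi_x+\phi_{xx}u_v$ we obtain
\begin{equation}\label{Zeq}
XZ+mZ=\psi_x,\qquad X(u_vZ)=u_v\psi_x-Z^2 .
\end{equation}
Integrate the second identity, noting that $\int u_v\,dv=0$. For large $t$ we have $u_v=U_v-tU_y$ and $Z=(U_v-t_*U_y)/(t-t_*)$. Letting $t\to\infty$,
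\[
\iiint Z^2\,dt\,dx\,dv=\iint U_y\,(U_v-t_*U_y)\,dy\,dv\preceq\norm{U_y}_2\norm{\nabla U}_2 .
\]
Since $U_y=\partial_yP\psi$, Step 1 and interpolation show that the right side is $\preceq\norm{P\psi}_2^{1/2}[\psi]_n^{3/2}$. Finally, test the first identity in \eqref{Zeq} against $\psi_x\beta(v)$. This gives $\norm{\psi_x}_2^2\preceq\norm Z_2[\psi]_2$, and \eqref{pestov} follows.

\emph{Step 4. Inversion.} Let $\lambda\ge0$ be the bottom of the spectrum of $1+\cK$. If $\lambda\le\frac12$, it is an eigenvalue. A normalized eigenfunction satisfies $\varphi=-(1-\lambda)^{-1}\cK\varphi$, so $[\varphi]_n\preceq1$ for all $n$ by \eqref{gain}. Then \eqref{positive} and \eqref{pestov} give
\[
1=\norm{\kappa\varphi}_2^2+\norm{(1-\kappa^2)^{1/2}\varphi}_2^2\preceq\lambda^{1/8}+\lambda .
\]
In all cases, therefore, $\norm{(1+\cK)^{-1}}\preceq1$.

Let $\varphi=\frac1{2\pi}(1+\cK)^{-1}|\partial_x|^{1/2}r$. By \eqref{gain} and induction, $[\varphi]_n\preceq[r]_{n+1}$. With $\psi=\kappa|\partial_x|^{1/2}\varphi$, formula \eqref{normal} gives $\rho_\psi=r$ wherever $\kappa=1$. Take $F=F_\psi$. The bounds follow from Step 1 and Lemma \ref{lem:flow}(a).
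\end{proof}

\section{Pulses without echoes}\label{sec:echo}

In this section we prove Proposition \ref{prop:step}. Fix $g,q,t_0,a$ as there, and put
\[
\omega=\omega_q,\qquad h=\frac1T,\qquad \ell=T^a,\qquad \nu=\frac{1-qa}4,\qquad\delta=T^{-\nu}.
\]
Two large integers $M$ and $M'\ge1/\nu$ will be chosen later, in this order. Constants may depend on all these fixed quantities, but not on $T$. A quantity is \emph{negligible} if it is $O(T^{-n})$ for every $n$.

\subsection{Two-scale functions}

We use the position $y=x-v(t-T)$ at time $T$ under free flight, and treat $w=Tv$ as an independent periodic variable. Thus $z=y-w$. Let $\fA$ be the space of series
\[
A=\sum_{(k,j)\in\Z^2}A_{k,j}(v)\,e^{i(ky+jw)},\qquad A_{k,j}(v)=\int e^{ivs}\,d\mathsf m_{k,j}(s),
\]
where the $\mathsf m_{k,j}$ are measures and all the norms
\[
|A|_n=\sum_{k,j}\int(1+|k|+|j|+|s|)^n\,d|\mathsf m_{k,j}|(s)
\]
are finite. These norms are submultiplicative. Derivatives and projections to sets of modes $(k,j)$ are continuous on $\fA$. We write $A=O(\lambda)$ if $|A|_n\le C_n\lambda$ for every $n$.

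The space $\fA$ contains the constants and every function with all derivatives in $L^2(\T^2\times\R)$, with norms controlled by Sobolev norms. The substitution $v\mapsto v/L$ with $L\ge1$ increases none of the norms. In particular $\omega$ and $\omega'/\omega$ belong to $\fA$, so $\omega\fA$ is stable under $\partial_v$. Since $\hat\omega$ is bounded and rapidly decreasing, the transforms $\hat G_{k,j}(s)$ of an element $G\in\omega\fA$ are continuous and rapidly decreasing in $(k,j,s)$. The inequalities $\norm{\hat u}_1^2\le C\norm u_2\norm{u'}_2$ and $\norm{s^n\hat u}_1\le C\norm{u^{(n)}}_{H^1}$ give
\begin{equation}\label{divide}
\beta(v/L)/\omega=O(L^q\log^2L)\qquad(L\ge2).
\end{equation}

Under free flight the mode $(k,j)$ with $k\ne0$ focuses at the time $t_{k,j}$, where
\[
t_{k,j}=T(1+j/k),\qquad s_{k,j}(t)=k(t-t_{k,j}).
\]
Indeed, the distribution $G(t,y,Tv,v)$ has density
\begin{equation}\label{density}
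\rho_k(t)=\sum_j\hat G_{k,j}\big(t,s_{k,j}(t)\big).
\end{equation}
Let $\Lambda=\{(k,j):k\neq0,\ t_{k,j}>0\}$. On $\Lambda$ we have $t_{k,j}\ge T/|k|$.

A \emph{kick of width $L\ge1$} is a real element $\chi\in\fA$ with modes in $\Lambda$ and support in $|v|\le2L$. Put $\psi_{k,j}=\hat\chi_{k,j}/2\pi$. To $\chi$ we associate a train of pulses and a time-dependent element of $\fA$:
\begin{align*}
\phi^\chi(t,x)&=h\sum_\Lambda|k|\,\psi_{k,j}\big(s_{k,j}(t)\big)\,e^{ikx},\\
\Psi(t)&=\sum_\Lambda|k|\,\psi_{k,j}\big(s_{k,j}(t)\big)\,e^{ivs_{k,j}(t)}e^{i(ky+jw)} .
\end{align*}
Then $\phi^\chi(t,y+v(t-T))=h\Psi(t,y,Tv,v)$, and
\[
\int_\R\Psi\,dt=\chi,\qquad\int_\R|\Psi(t)|_n\,dt=|\chi|_n .
\]
By Bernstein's inequality and the bound $h|t|\le1+|j|+h|s_{k,j}(t)|$,
\begin{equation}\label{phibounds}
\int(T+|t|)\norm{\partial_t^i\partial_x^n\phi^\chi}_\infty dt\le CL^i|\chi|_{i+n+1},\qquad
\norm{\partial_t^i\partial_x^n\phi^\chi}_\infty\le ChL^{i+1}|\chi|_{i+n+1}.
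\end{equation}
The function $G(t,y,Tv,v)$ solves the Vlasov equation with potential $\phi^\chi$ if
\begin{equation}\label{twoscale}
\partial_tG=\{\Psi,G\}+h\{\Psi,G\}',
\end{equation}
where
\[
\{\Psi,G\}=\Psi_yG_w-\Psi_wG_y,\qquad\{\Psi,G\}'=\Psi_yG_v-\Psi_vG_y .
\]
Our initial state is $G_*=g(y-w,v)$. It belongs to $\omega\fA$ by (A1), and its modes have the form $(m,-m)$.

We will use the following separation of times. If $\chi=O(1)$, the modes with $|k|+|j|>T^{1/10}$ are negligible. Up to a negligible error in $L^1_t\fA$, each remaining mode of $\Psi$ is supported in $|t-t_{k,j}|\le T^{1/2}$. Two distinct focusing times of such modes differ by at least $T^{4/5}$. Finally,
\begin{equation}\label{bracket}
\{\Psi,G\}_{k,j}=-\sum_{k',j'}(k'j-kj')\,\Psi_{k',j'}\,G_{k-k',j-j'},
\end{equation}
so pulses with $t_{k',j'}=t_{k,j}$ do not contribute to the mode $(k,j)$ of this bracket.

\subsection{The M\"obius kick}

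Let $\alpha_0=1/(20|\beta|_0)$ and $\alpha(v)=\alpha_0\beta(v/\ell)$, so that $|\alpha|_0=1/20$. Define a kick of width $\ell$ and a phase by
\[
\chi^0=\sum_{k\ne0}\frac{\alpha^{|k|}}{k^2}e^{iky},\qquad
\Theta=y-\partial_y\chi^0=y+2\sum_{k\ge1}\frac{\alpha^k}k\sin ky .
\]
Then $\chi^0=O(1)$, and
\begin{equation}\label{mobius}
e^{i\Theta}=\frac{e^{iy}-\alpha}{1-\alpha e^{iy}},\qquad|\Theta_y-1|_0=|\partial_y^2\chi^0|_0\le\frac2{19}<\frac18 .
\end{equation}
Let $\Psi^0$ be associated with $\chi^0$. It does not depend on $w$. So the equation $\partial_tG=\{\Psi^0,G\}$ is solved by the shift
\[
\cU(t)G=G\big(y,w+Q(t,y,v),v\big),\qquad Q(t)=\int_{-\infty}^t\Psi^0_y\,dt' .
\]

The operators $\cU(t)^{\pm1}$ are continuous on $\fA$, uniformly in $t$ and $T$. To see this, write $Q=\tilde Q(y,v/\ell)$. The $k$-th coefficient of $\tilde Q$ is obtained from $i(\alpha_0\beta)^{|k|}/k$ by restricting its Fourier transform to a half-line. Hence $\tilde Q$ is bounded in every Sobolev space. Since $\tilde Q$ is real, $\norm{e^{ij\tilde Q}-1}_{H^n}\le C_n\jap j^{n+1}$. So each norm $|e^{ijQ}|_n$ grows at most polynomially in $j$, which is what we need.

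Up to negligible errors, $\cU(t)$ is the identity for $t\le T-T^{1/2}$ and equals $\cU(\infty)$ for $t\ge T+T^{1/2}$. Moreover
\begin{equation}\label{after}
\cU(\infty)G_*=g(\Theta-w,v)=\sum_mg_m(v)\,e^{im\Theta}e^{-imw}.
\end{equation}
By \eqref{mobius}, the terms with $m>0$ have only modes with $k\ge0$, $j\le-1$. Those with $m<0$ have only modes with $k\le0$, $j\ge1$. None of these focuses at a time $\ge T$. This is the absence of echoes.

\subsection{The error in the Poisson equation}

Consider kicks $\chi=\chi^0+\chi^1$ with $\chi^1=O(\delta)$, and write $\Psi=\Psi^0+\Psi^1$ accordingly. Put $\cL G=\{\Psi^1,G\}+h\{\Psi,G\}'$, and define
\[
G^{(0)}=\cU(t)G_*,\qquad G^{(i+1)}(t)=\cU(t)\int_{-\infty}^t\cU(t')^{-1}\cL G^{(i)}(t')\,dt',\qquad G=\sum_{i=0}^{M'}G^{(i)} .
\]
Then $G^{(i)}=\omega\,O(\delta^i)$ uniformly in $t$. The sum $G$ solves \eqref{twoscale} with the extra term $-\cL G^{(M')}$ on the right, and this term is $\omega\,O(\delta^{M'+1})$ in $L^1_t$. In view of \eqref{density} we define the \emph{error} $\fe(\chi)$, a real series with modes in $\Lambda$, by
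\[
\hat\fe_{k,j}(s)=\hat G_{k,j}\big(t_{k,j}+s/k,\,s\big)-\varsigma h|k|^3\psi_{k,j}(s).
\]

\begin{lemma}\label{lem:correct}
We have $\fe(\chi^0)=O(h)$, and $\fe(\chi)=O(1)$ for $\chi$ as above. Let $e=O(\lambda)$ be a kick of width $L$, where $\lambda\le\delta$. Then there is a kick $\chi'=O(\lambda)$ of width $L$ such that
\begin{equation}\label{correct}
\fe(\chi+\chi')-\fe(\chi)=\omega e+\omega\,O(\delta\lambda)+O(h\lambda).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. Freezing the time.} We claim that
\begin{equation}\label{freeze}
\fe(\chi)=\sum_\Lambda G_{k,j}(t_{k,j})\,e^{i(ky+jw)}+O(h),
\end{equation}
and that the remainder changes by $O(h\lambda)$ when $\chi$ changes by $O(\lambda)$.

The term $h|k|^3\psi_{k,j}$ has these properties. It remains to estimate the integral of $\partial_t\hat G_{k,j}(t',s)$ over $t'$ between $t_{k,j}$ and $t_{k,j}+s/k$. The contributions of $h\{\Psi,G\}'$ and $\cL G^{(M')}$ are bounded by their norms in $L^1_t\fA$, which are $O(h)$. For the main bracket, note that $|s_{k,j}(t')|\le|s|$ on this interval. Hence the coefficient in \eqref{bracket} satisfies
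\[
|k'j-kj'|=h\,\big|k\,s_{k',j'}(t')-k's_{k,j}(t')\big|\le h\big(|k|\,|s_{k',j'}(t')|+|k'|\,|s|\big).
\]
Its contribution to the $n$-th norm is therefore at most $Ch\int|\Psi|_{n+2}|G|_{n+2}\,dt'=O(h)$. All these expressions are multilinear in $\Psi$ and the $G^{(i)}$, which change by $O(\lambda)$ when $\chi$ does. This proves the claim, and with it $\fe(\chi)=O(1)$.

If $\chi=\chi^0$, then $G=\cU(t)G_*+O(h)$. For $(k,j)\in\Lambda$ with $j\neq0$, the mode $(k,j)$ of $\cU(t_{k,j})G_*$ is negligible: use the form of $G_*$ if $t_{k,j}<T$, and \eqref{after} if $t_{k,j}>T$. For $j=0$ it vanishes, because $\cU$ preserves $j$ and does not change the modes with $j=0$. So $\fe(\chi^0)=O(h)$.

\emph{Step 2. Linearization.} Adding $\chi'=O(\lambda)$ to $\chi$ changes $G$ by $G'+\omega\,O(\delta\lambda)$, uniformly in time, where
\[
G'(t)=\cU(t)\int_{-\infty}^t\cU(t')^{-1}\{\Psi',\cU(t')G_*\}\,dt' .
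\]
It suffices to arrange that $G'_{k,j}(t_{k,j})=\omega e_{k,j}$ on $\Lambda$, up to negligible multiples of $\lambda$, which we omit below. By reality we need only consider $k\ge1$. We look for $\chi'=2\operatorname{Re}(\chi^-+\chi^+)$, where
\begin{itemize}
\item $\chi^-$ has modes with $k\ge1$ and $-k<j\le-1$, which act before the time $T$;
\item $\chi^+$ has modes with $k\ge1$ and $j\ge0$, which act at or after the time $T$.
\end{itemize}
Let $g_-(z,v)=\sum_{m\le-1}g_m(v)e^{imz}$, and put
\[
\Gamma_*=(\partial_zg_-)(y-w,v),\qquad\Gamma=\cU(\infty)\Gamma_* .
\]
Both have only modes with $k\le0$ and $j\ge1$. We have $\partial_zg_-=-ie^{-iz}\,\overline{\partial_\zeta g_+(e^{iz},v)}$. By (A1) and (A3), $\omega/\partial_zg_-$ is a multiple of $e^{iz}$ plus a Schwartz function. It contains only harmonics $e^{imz}$ with $m\le1$, because $1/\partial_\zeta g_+$ is holomorphic in the disc. Thus $\omega/\Gamma_*$ and $\omega/\Gamma$ are $O(1)$ and have only modes with $j\ge-1$.

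\emph{Step 3. The modes that focus up to the time $T$.} Let $k\ge1$ and $-k<j\le0$. The bracket with $G_*$ preserves $k+j$, and $t_{k,j}=T(k+j)/k$. So a pulse $(k',j')$ contributes to $G'_{k,j}(t_{k,j})$ exactly when $k'+j'=k+j$ and $k'>k$. These are the pulses of $\chi^-$, acting on the harmonics in $g_-$. Hence
\[
G'_{k,j}(t_{k,j})=-\big[\Gamma_*\,(\partial_y+\partial_w)\chi^-\big]_{k,j}.
\]
Let $e^-$ be the part of $e$ with $k\ge1$ and $j\le0$. All modes of $A=\omega e^-/\Gamma_*$ have $k+j\ge1$. Let $A^-$ be the part of $A$ with $j\le-1$, and set
\[
\chi^-=-(\partial_y+\partial_w)^{-1}A^-=O(\lambda).
\]
The product $\Gamma_*(A-A^-)$ has only modes with $j\ge1$. Therefore $G'_{k,j}(t_{k,j})=\omega e_{k,j}$ for $j\le0$.

\emph{Step 4. The modes that focus after the time $T$.} Let $k\ge1$ and $j\ge1$. By the time $t_{k,j}$ all of $\chi^-$ has acted. It contributes the mode $(k,j)$ of $\cU(\infty)\{2\operatorname{Re}\chi^-,G_*\}$, which is a known element of size $\omega\,O(\lambda)$. Subtract this contribution from $\omega e$, and call $\omega e^+$ the part of the difference with $k,j\ge1$.

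The other pulses act on the state \eqref{after}. This is true also of those with $j'=0$, because $\cU$ commutes with $\partial_w$ and with multiplication by functions of $(y,v)$. Suppose that such a pulse $(k',j')$ reaches the mode $(k,j)$ through the term $m$ of \eqref{after}. If $m>0$, then $j'>j$ and $0<k'\le k$, so the pulse acts after $t_{k,j}$ and does not count. If $m<0$, then $k'\ge k$ and $0\le j'<j$, so the pulse acts before $t_{k,j}$. We must therefore solve
\begin{equation}\label{late}
-\Pi_+\big[\Gamma\,(\partial_y+\Theta_y\partial_w)\chi^+\big]=\omega e^+,
\end{equation}
where $\Pi_+$ is the projection to $k\ge1$. Multiplication by $\Gamma$ preserves the series with modes $k\le0$. So \eqref{late} follows from
\[
\Pi_+(\partial_y+\Theta_y\partial_w)\chi^+=-\Pi_+[\omega e^+/\Gamma].
\]
The right side is $O(\lambda)$ and has modes $k\ge1$, $j\ge0$. In terms of $A^+=(\partial_y+\partial_w)\chi^+$, the left side is
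\[
A^++\Pi_+\big[(\Theta_y-1)\,\mathsf MA^+\big],
\]
where $\mathsf M$ is the multiplier $j/(k+j)\in[0,1]$. We solve by a Neumann series. For $\xi_0,\dots,\xi_i\in\Z^2\times\R$ we have
\[
(1+|\xi_0+\dots+\xi_i|)^n\le(i+1)^n\sum_l(1+|\xi_l|)^n .
\]
Together with \eqref{mobius}, this bounds the $n$-th norm of the $i$-th term by $C_n(i+1)^{n+1}8^{-i}\lambda$. Hence $\chi^+=O(\lambda)$.

All the operations in Steps 3 and 4 are pointwise in $v$, so $\chi'$ has width $L$.
\end{proof}

\subsection{Comparison with the Vlasov equation}

Let $\chi=\chi^0+\chi^1$ as above have width $L$, where $\ell\le L\le T$. Put $\phi=\vartheta(t)\phi^\chi$, where the cutoff $\vartheta\in[0,1]$ has bounded derivatives, is supported in $[t_0+1,T^2]$, and equals $1$ on $[t_0+2,T^2-1]$. By \eqref{phibounds} and \eqref{mobius},
\begin{equation}\label{small}
\int t\norm{\phi_{xx}}_\infty dt\le|\partial_y^2\chi^0|_0+O(\delta)\le\tfrac14
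\end{equation}
for large $T$. So \eqref{W} holds with $\tau=T^2$, and Lemma \ref{lem:time} applies.

Let $f^\chi$ solve \eqref{lin} with $f^\chi(0)=g$. Denote its profile by $g^\chi(t)$ and its density by $\rho^\chi$. The residual in the Poisson equation is
\[
r=-\varsigma\phi_{xx}-(\rho^\chi-\bar\rho^\chi)\qquad(t\ge t_0).
\]
By (A2) it vanishes on $[t_0,t_0+1]$, and we extend it by zero to $t<t_0$. In the rest of this section the exponents in the powers $T^C$ and $T^{C_n}$ do not depend on $M$ or $M'$.

\begin{lemma}\label{lem:compare}
Uniformly in $t\ge t_0$,
\begin{align}
\norm{g^\chi(t)-G(t,z+Tv,Tv,v)}_{n,q}&=O(T^{C_n}\delta^{M'}),\label{cmp1}\\
\sum_{k\neq0}\Big|r_k(t)+\sum_{j:\,(k,j)\in\Lambda}\hat\fe_{k,j}\big(s_{k,j}(t)\big)\Big|&=O(T^C\delta^{M'}).\label{cmp2}
\end{align}
If $L'/L$ is at least a fixed positive power of $T$, then
\begin{equation}\label{cmp3}
\big(1-\beta(v/L')\big)\,\fe(\chi)=O(T^C\delta^{M'/2}).
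\end{equation}
\end{lemma}

\begin{proof}
The restriction of $\Psi$ to $t\le T^{1/2}$ and to $t\ge T^2-1$ is negligible in $L^1_t\fA$. So $G(t)-G_*$ is $\omega$ times a negligible term for $t\le T^{1/2}$, and $G$ solves the Vlasov equation for $\phi$ up to a source that is $\omega\,O(\delta^{M'})$ in $L^1_t$. Duhamel's formula and Lemma \ref{lem:flow}(a) give \eqref{cmp1}.

For \eqref{cmp2} we use \eqref{cmp1} with $n=2$, and \eqref{density}. It remains to discard the modes with $k\neq0$ and $t_{k,j}\le0$. For $t\le T^{1/2}$ they contribute $\hat g_k(kt)=0$, up to a negligible error. For $t\ge T^{1/2}$ they are negligible because $|s_{k,j}(t)|\ge T^{1/2}$.

For \eqref{cmp3}, recall that $\fe=O(1)$. So we may assume $|k|+|j|\le T^{1/10}$. By \eqref{cmp2} and the rapid decay of $\hat\fe$, the function $\hat\fe_{k,j}(s)$ differs from
\[
-\beta(s/T^{1/2})\,r_k(t_{k,j}+s/k)
\]
by $O(T^C\delta^{M'})$ in $L^1_s$. By Lemma \ref{lem:time} and \eqref{phibounds}, the $i$-th derivative of this function is $O(T^3L^i)$ in $L^1_s$. The multiplier $1-\beta(v/L')$ therefore maps it to a function of $L^1$ norm $O(T^3(L/L')^i)$ for every $i$, which is negligible. This bounds the norm $|\cdot|_0$ of the left side of \eqref{cmp3} by $O(T^C\delta^{M'})$. The other norms follow from $|A|_n^2\le|A|_0|A|_{2n}$.
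\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}

\emph{Step 1. Iteration.} Choose exponents $a=a_0<a_1<\dots<a_M\le a+\nu/(2q)$, and put $L_m=T^{a_m}$. For large $T$,
\begin{equation}\label{params}
L_M\le T,\qquad hL_M^q\log^2L_M\le\delta,\qquad\delta L_M=o(\ell).
\end{equation}
Take $M'$ so large that the quantities $T^C\delta^{M'/2}$ which occur in this proof are at most $h\delta^M$. For $m=1,\dots,M$ we construct kicks $\chi_m=\chi^0+O(\delta)$ of width $L_{m-1}$ with
\begin{equation}\label{induct}
\fe(\chi_m)=\omega\,O(\delta^m)+O(h\delta^{m-1}).
\end{equation}
By Lemma \ref{lem:correct} we can start with $\chi_1=\chi^0$. Given $\chi_m$, let
\[
e=-\beta(v/L_m)\,\fe(\chi_m)/\omega .
\]
This is a kick of width $L_m$, and $e=O(\delta^m)$ by \eqref{divide}, \eqref{params} and \eqref{induct}. Let $\chi'$ be given by Lemma \ref{lem:correct}, and put $\chi_{m+1}=\chi_m+\chi'$. Then
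\[
\fe(\chi_{m+1})=\big(1-\beta(v/L_m)\big)\fe(\chi_m)+\omega\,O(\delta^{m+1})+O(h\delta^m),
\]
and \eqref{cmp3} gives \eqref{induct} for $m+1$. From now on $\chi=\chi_M$, so that $\fe(\chi)=O(\delta^M)$.

\emph{Step 2. The exact solution.} By Lemma \ref{lem:flow}(a), $\norm{g^\chi(t)}_{n,q}=O(T^{C_n})$ uniformly in $t$. Hence $|r|=O(T^{C_n}\jap t^{-n})$ for every $n$. Interpolating on unit time intervals with the bounds of Lemma \ref{lem:time} and \eqref{phibounds}, we find that $r\in\cS$ and $[r]_n=O(T^{C_n})$.

Use \eqref{cmp2} for $t\le\delta^{-M'/2}$, and the bound $|r|=O(T^Ct^{-2})$ for larger $t$. This gives $\norm r_{L^1}=O(\delta^M)$. Since $[r]_0^2\le\norm r_{L^1}\norm r_{L^\infty}$ and $[r]_n^2\le C[r]_0[r]_{2n}$, we conclude that
\[
[r]_n=O(T^{C_n}\delta^{M/4}).
\]
Let $F$ be given by Proposition \ref{prop:control}. Then $f=f^\chi+F$ solves \eqref{VP} on $[t_0,\infty)$, and its potential is exactly $\phi$. The exponents $C_n$, and those hidden in $\preceq$, do not depend on $M$. We now fix $M$ so large that the profile of $F$ is $O(\delta)$ in $\norm\cdot_{N+2,q}$, uniformly in time.

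\emph{Step 3. The five properties.} Property (i) follows from $g^\chi(t_0)=g$. Property (ii) follows from \eqref{small} and \eqref{phibounds}.

For $|t-T|\le1/(2\ell)$, \eqref{phibounds} and \eqref{params} give
\[
\phi_1(t)=\frac{h\alpha_0}{2\pi}\int\beta(v/\ell)\cos\big(v(t-T)\big)\,dv+o(h\ell).
\]
The integral is at least $2\ell\cos1$, which proves (iii).

The density is constant for $t\ge T^2$, so $g^\sharp$ satisfies (A2) at that time. By Lemma \ref{lem:flow}(a), and since $F$ has a Schwartz profile, all the norms $\norm{g^\sharp-g}_{n,q+1}$ are finite. By \eqref{cmp1} and \eqref{after},
\begin{equation}\label{final}
g^\sharp(z,v)=g\big(\Theta(z+Tv,v)-Tv,\,v\big)+\text{remainder},
\end{equation}
where the remainder and its first two $z$ derivatives are at most $C\delta\omega$. For each $v$, the change of variable in \eqref{final} is the boundary value of the disc automorphism
\[
\mathfrak m(\zeta)=\frac{\zeta-\alpha e^{-iTv}}{1-\alpha e^{iTv}\zeta},\qquad|\mathfrak m'|\ge\frac{1-\alpha_0}{1+\alpha_0}.
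\]
So the main term in \eqref{final} equals $g_0+2\operatorname{Re}g_+(\mathfrak m(e^{iz}),v)$. It follows that $\partial_\zeta g^\sharp_+$ differs from $\mathfrak m'\cdot(\partial_\zeta g_+)\circ\mathfrak m$ by at most $C\delta\omega$. For large $T$ both parts of (A3) therefore hold for $g^\sharp$. This proves (iv).

By the mean value property, $g_0^\sharp$ differs from $g_0+2\operatorname{Re}g_+(-\alpha e^{-iTv},v)$ by at most $C\delta\omega$. The Riemann--Lebesgue lemma gives
\[
\int g_0^\sharp\,e^{iTv}\,\overline{g_1}\,\beta\,dv\longrightarrow-\alpha_0\int|g_1|^2\beta\,dv\qquad(T\to\infty).
\]
The limit is not zero, because $g_1=\partial_\zeta g_+(0,\cdot)$ and (A3) holds. The test function $e^{iTv}\overline{g_1}\beta$ has norm $O(T^{-\sigma})$ in $H^{-\sigma}$, and (v) follows.\qed

\section{Damping without trapping}\label{sec:damp}

We prove Theorem \ref{thm:damp}. Along each orbit let $m=\dot\xi/\xi$, with $\xi$ as in Definition \ref{def:trap}. This defines a function of $(t,x,v)$ for $t>0$, and $Xm=-m^2-\phi_{xx}$. Since $\rho$ is bounded, $|\phi_{xx}|\le B^2$ for some $B>0$. Comparison with the equation $\dot m=-m^2+B^2$ gives
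\[
-B\le m\le B\coth(Bt).
\]
The lower bound holds because otherwise $m$ would reach $-\infty$ in finite time.

Let $\Omega(v)=2A\,\omega_1(v/R)$ with $R\ge1$; we may assume $A>0$. Then $0\le f\le\Omega/2$. We fix $R=R(A)$ so large that
\[
\int\frac{(\Omega')^2}\Omega\,dv=\frac{2A}R\int\frac{(\omega_1')^2}{\omega_1}\,dv\le\frac12 .
\]
Define
\[
W=\Omega-\varsigma f\ge\Omega/2,\qquad H(t)=\iint m\,W\,dx\,dv .
\]
The mass $\mathsf w=\iint W\,dx\,dv$ is constant in time and at most $C(A)$. We have $XW=-\phi_x\Omega'$. By the Poisson equation,
\[
\iint\phi_{xx}W\,dx\,dv=-\varsigma\int\phi_{xx}\,\rho\,dx=\norm{\rho-\bar\rho}_2^2 .
\]
Differentiating $H$ along the flow, which preserves area, we get
\[
H'=-\iint m^2W\,dx\,dv-\norm{\rho-\bar\rho}_2^2-\iint m\,\phi_x\,\Omega'\,dx\,dv .
\]
Now $|m\phi_x\Omega'|\le\frac12m^2W+\phi_x^2(\Omega')^2/\Omega$ and $\norm{\phi_x}_2\le\norm{\rho-\bar\rho}_2$. With the Cauchy--Schwarz inequality this yields
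\begin{equation}\label{hopf}
H'+\frac{H^2}{2\mathsf w}+\frac12\norm{\rho-\bar\rho}_2^2\le0 .
\end{equation}
Since $H$ is finite for all $t>0$, the inequality $H'\le-H^2/(2\mathsf w)$ forces $0\le H(t)\le2\mathsf w/t$. Integrating \eqref{hopf} gives \eqref{damp} with the constant $4\mathsf w$.

Finally, $E$ is bounded and $f\le A\omega_1$. Following the orbits for a time $\theta\le1$,
\[
|\rho_k(t+\theta)-\rho_k(t)|\le A\int\omega_1(v)\min\big(2,\,C|k|\jap v\theta\big)\,dv .
\]
So each $\rho_k$ with $k\ne0$ is uniformly continuous. It is square integrable at infinity, hence it tends to zero. As $\rho$ is bounded in $L^2$, we conclude that $\norm{E(t)}_\infty\le\sum_{k\ne0}|\rho_k(t)|/|k|\to0$.\qed

\section{Final steps of the proof of Theorem \ref{thm:slow}}\label{sec:final}

\subsection{Restoring admissibility}

Let $\varpi$ be a smooth real function that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. For $\tau>0$ let $\Pi_\tau$ be the operator that multiplies $\hat g_k(s)$ by $\varpi(s/k-\tau)$ for $k\ne0$, and does not change the mode $k=0$. It preserves real functions. Its output satisfies (A2) at time $\tau+1$, and it fixes the functions that satisfy (A2) at time $\tau$. The Fourier transform of a symbol is smooth and rapidly decreasing away from the origin. Hence, if $g$ satisfies (A1), then $g-\Pi_\tau g$ is a Schwartz function, and it tends to zero in the Schwartz class as $\tau\to\infty$.

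\begin{lemma}\label{lem:reset}
Let $g^\sharp$ be as in Proposition \ref{prop:step}, with $T$ fixed, and let $\tau=T^2$.
\begin{itemize}
\item[(a)] $g^\sharp$ is a limit of $(q,\tau+1)$-admissible profiles in every norm $\norm\cdot_{n,q}$.
\item[(b)] If $q\ge2$, it is a limit of $(q+1,\tau+1)$-admissible profiles in every norm $\norm\cdot_{n,q-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $g^\flat=\omega_q(c_0+c_1\cos z)$ be the tail of $g$ in (A1). Put $\beta_R=\beta(v/R)$ with $R$ large. Let $\lambda_R=1$ in case (a), and $\lambda_R=\beta_R+(1-\beta_R)R/\jap v$ in case (b). Define
\[
g^R=\Pi_\tau\big[\lambda_R\big(g^\flat+\beta_R(g^\sharp-g^\flat)\big)\big].
\]
This function satisfies (A1) with the required exponent, and (A2) at time $\tau+1$. Since $\Pi_\tau g^\sharp=g^\sharp$,
\[
g^R-\lambda_Rg^\sharp=[\Pi_\tau,\lambda_R]\,g^\sharp-\Pi_\tau\big[\lambda_R(1-\beta_R)(g^\sharp-g^\flat)\big].
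\]
On the mode $k\neq0$, the operator $\Pi_\tau$ is the convolution with a multiple of the Dirac mass plus a principal value kernel bounded by $C_n|v|^{-1}\jap{kv}^{-n}$. It therefore preserves bounds by the weight $\lambda_R\omega_q$, uniformly in $R$, with the loss of finitely many derivatives. The derivatives of $\lambda_R$ are $O(\lambda_R/R)$, and $g^\sharp-g^\flat$ is $O(\omega_q/\jap v)$ with all its derivatives. So every derivative of $g^R-\lambda_Rg^\sharp$ is $O(\lambda_R\omega_q/R)$. This gives (A3) for large $R$, and the stated convergence as $R\to\infty$.
\end{proof}

\subsection{Infinitely many pulses}

For part (a) of Theorem \ref{thm:slow}, put
\[
q_n=q_n'=q,\qquad a_n=\frac{n+1}{(n+2)\,q}.
\]
For part (b), put
\[
q_n=N+1+n,\qquad q_n'=q_n-1,\qquad a_n=\frac1{2q_n}.
\]
If $t_0$ is large, the function
\[
g^0=\mu+\epsilon_0\,\Pi_{t_0-1}\big[\omega_{q_0}(2+\cos z)\big]
\]
is $(q_0,t_0)$-admissible for every $\epsilon_0>0$. Fix such a $t_0\ge2$, and then take $\epsilon_0$ so small that $\norm{g^0(x-t_0v,v)-\mu}_{N,q_0}\le\epsilon/2$. We build the solution on $[t_0,\infty)$ and shift time at the end. Accordingly, $\xi$ now solves \eqref{jacobi} with $\xi(t_0)=0$ and $\dot\xi(t_0)=1$.

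We construct solutions $f^n$ on $[t_0,\infty)$, times $t_0<T_0<t_1<T_1<\cdots$ tending to infinity, and constants $c_n>0$. For $t\ge t_n$ the profile of $f^n$ will be a $(q_n,t_n)$-admissible function $g^n$. In addition, the following strict inequalities will hold for $f^n$:
\begin{itemize}
\item[(1)] $\int_{t_0}^{t_n}\norm{\phi_{xx}}_\infty dt<1$;
\item[(2)] for each $i\le n$, the infimum of $\dot\xi$ over all orbits and all times in $[t_0,t_i]$ is larger than $c_i$;
\item[(3)] for each $i<n$, $\ |\phi_1(t)|>\frac12c_*T_i^{a_i-1}$ when $|t-T_i|\le\frac12T_i^{-a_i}$;
\item[(4)] for each $i<n$, the $x$-average of $f^n(t_{i+1})$ has norm larger than $i$ in $H^{1/(i+1)}$.
\end{itemize}
We also require $T_n^{a_n}\ge n$ and
\begin{equation}\label{cauchy}
\sup_{[t_0,t_n]}\norm{f^{n+1}-f^n}_{N+n,\,q_n'}\le2^{-n-2}\epsilon .
\end{equation}
Conditions (1)--(4) concern only the interval $[t_0,t_n]$. They persist if the solution is changed slightly in $\sup_{[t_0,t_n]}\norm\cdot_{1,1}$, since this norm controls $\phi$ in $C^3_x$. We start from $f^0=g^0(x-tv,v)$ and $c_0=\frac12$.

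Given $f^n$, apply Proposition \ref{prop:step} to $g^n$, with the exponent $a_n$ and with $N+n$ derivatives. Extend the resulting solution $\tilde f$ backwards to $t_0$. By (i) and Lemma \ref{lem:cauchy}, $\tilde f\to f^n$ in $\sup_{[t_0,t_n]}\norm\cdot_{N+n,q_n}$ as $T\to\infty$. For large $T$, therefore, $\tilde f$ inherits (1)--(4) on $[t_0,t_n]$ and satisfies \eqref{cauchy} strictly. Put $T_n=T$ and $t_{n+1}=T^2+1$. By (ii), (iii) and (v), $\tilde f$ satisfies the new instances of (1), (3) and (4) if $T$ is large.

It remains to extend (2). For $t\ge t_n$,
\[
\xi(t)=\dot\xi(t_n)(t-t_*)-\int_{t_n}^t(t-\sigma)\,\phi_{xx}\,\xi\,d\sigma,\qquad t_*=t_n-\frac{\xi(t_n)}{\dot\xi(t_n)}\le t_n .
\]
Here $t_*$ is bounded, uniformly in the orbit and in $T$. By (ii), $\int_{t_n}^\infty(\sigma-t_*)\norm{\phi_{xx}}_\infty d\sigma\le\frac13$ for large $T$. Hence $|\xi(t)|\le\frac32\dot\xi(t_n)(t-t_*)$, and so $\dot\xi(t)\ge\frac12\dot\xi(t_n)$. Thus (2) holds for $i=n+1$ with $c_{n+1}=c_n/2$.

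Now fix $T$. Let $g^{n+1}$ be a $(q_{n+1},t_{n+1})$-admissible approximation of $g^\sharp$ given by Lemma \ref{lem:reset}. Let $f^{n+1}$ be the solution with profile $g^{n+1}$ at time $t_{n+1}$. If the approximation is close enough, Lemma \ref{lem:cauchy} shows that $f^{n+1}$ satisfies (1)--(4) and \eqref{cauchy}. This completes the induction.

By \eqref{cauchy}, the $f^n$ converge on bounded time intervals to a solution $f$, and $\norm{f(t_0)-\mu}_{N,q_0'}\le\epsilon$. In case (a) all the norms $\norm{f(t_0)}_{n,q}$ are finite. In case (b) the norms $\norm{f(t_0)}_{N+n,N+n}$ are finite for all $n$, so $f(t_0)$ is a Schwartz function. Each $f^n$ is positive by (A3), so $f\ge0$.

The limit satisfies (1)--(4) for every $n$, with non-strict inequalities. By (1), velocities change by a bounded amount over all time, so $\sup_t\norm{f(t)}_{0,1}<\infty$. By (2), the solution is non-trapping. Condition (4) gives \eqref{noscatter}. Since $|E_1|=|\rho_1|=|\phi_1|$, condition (3) gives
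\[
\norm{E(T_n)}_{L^2}\ge c\,T_n^{a_n-1},\qquad\int_{T_n-1}^\infty\norm{\rho-\bar\rho}_{L^2}^2\,dt\ge c\,T_n^{a_n-2}
\]
with $c>0$ independent of $n$. In case (a), $a_n\to1/q$, and \eqref{slow} follows. In case (b), $T_n^{a_n}\ge n$, so $T_n\norm{E(T_n)}_{L^2}\to\infty$. Setting $f_{in}=f(t_0)$ completes the proof of Theorem \ref{thm:slow}.\qed

\begin{thebibliography}{99}
\bibitem{Bed} J. Bedrossian, Nonlinear echoes and Landau damping with insufficient regularity, \emph{Tunis. J. Math.} 3 (2021), 121--205.
\bibitem{BMM} J. Bedrossian, N. Masmoudi and C. Mouhot, Landau damping: paraproducts and Gevrey regularity, \emph{Ann. PDE} 2 (2016), Art. 4.
\bibitem{BP} M. Bialy and L. Polterovich, Hopf-type rigidity for Newton equations, \emph{Math. Res. Lett.} 2 (1995), 695--700.
\bibitem{CM} E. Caglioti and C. Maffei, Time asymptotics for solutions of Vlasov--Poisson equation in a circle, \emph{J. Statist. Phys.} 92 (1998), 301--323.
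\bibitem{Glass} O. Glass, On the controllability of the Vlasov--Poisson system, \emph{J. Differential Equations} 195 (2003), 332--379.
\bibitem{GOM} R. W. Gould, T. M. O'Neil and J. H. Malmberg, Plasma wave echo, \emph{Phys. Rev. Lett.} 19 (1967), 219--222.
\bibitem{GNR} E. Grenier, T. T. Nguyen and I. Rodnianski, Landau damping for analytic and Gevrey data, \emph{Math. Res. Lett.} 28 (2021), 1679--1702.
\bibitem{Hopf} E. Hopf, Closed surfaces without conjugate points, \emph{Proc. Nat. Acad. Sci. USA} 34 (1948), 47--51.
\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer, Nonlinear Landau damping and wave operators in sharp Gevrey spaces, arXiv:2405.04473.
\bibitem{Isi} M. B. Isichenko, Nonlinear Landau damping in collisionless plasma and inviscid fluid, \emph{Phys. Rev. Lett.} 78 (1997), 2369--2372.
\bibitem{Landau} L. D. Landau, On the vibrations of the electronic plasma, \emph{J. Phys. USSR} 10 (1946), 25--34.
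\bibitem{LZ} Z. Lin and C. Zeng, Small BGK waves and nonlinear Landau damping, \emph{Comm. Math. Phys.} 306 (2011), 291--331.
\bibitem{Luo} Y. Luo, Infinitely many plasma echo cascades and Sobolev norm divergence at the Gevrey-3 threshold, arXiv:2611.25540.
\bibitem{MV} C. Mouhot and C. Villani, On Landau damping, \emph{Acta Math.} 207 (2011), 29--201.
\bibitem{Muk} R. G. Mukhometov, The reconstruction problem of a two-dimensional Riemannian metric, and integral geometry, \emph{Dokl. Akad. Nauk SSSR} 232 (1977), 32--35.
\bibitem{Penrose} O. Penrose, Electrostatic instabilities of a uniform non-Maxwellian plasma, \emph{Phys. Fluids} 3 (1960), 258--265.
\bibitem{PU} L. Pestov and G. Uhlmann, Two dimensional compact simple Riemannian manifolds are boundary distance rigid, \emph{Ann. of Math.} 161 (2005), 1093--1110.
\bibitem{ZZ} W. Zhao and R. Zi, Stability of plasma echo growth and the sharp Sobolev stability threshold for the Vlasov--Poisson--Landau equation, arXiv:2611.20080.
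\bibitem{Zil} C. Zillinger, On echo chains in Landau damping: self-similar solutions and Gevrey 3 as a linear stability threshold, arXiv:2001.00513.
\end{thebibliography}

\end{document}
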